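# Conductivity of Liquid Alloys in Small Supercells: A Proof of the Faber–Ziman Law at All Concentrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kubo–Greenwood conductivity of a weakly scattering liquid alloy is given by the Faber–Ziman formula, uniformly in the concentration. The ions may have chemical and bond-angle order, subject to a standard clustering bound. The error is a power of the scattering strength. The result holds for one ionic configuration and one random **k** point, with a broadening much smaller than the scattering rate. The supercell needs only $N_a\gtrsim(k_F\ell)^{1+\epsilon}$ atoms, where $\ell$ is the mean free path, so it may be far shorter than $\ell$. This exponent is optimal: for $N_a\lesssim(k_F\ell)^{1-\epsilon}$ the current does not relax. With the $\Gamma$ point alone, spurious gaps persist up to $N_a\sim(k_F\ell)^{3/2-\epsilon}$. The results are asymptotic, and we discuss what they imply for liquid Ga$_x$As$_{1-x}$.

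## I. Introduction

The conductivity of a liquid metal is usually computed in one of two ways. First-principles studies apply the Kubo–Greenwood formula to a few ionic configurations in a periodic cell. The theory of Ziman and Faber [1,2] expresses the resistivity through the partial structure factors. The traditional link between the two is a formal summation of selected diagrams [3], which does not bound the terms left out.

Liquid Ga$_x$As$_{1-x}$ illustrates the problem. Following work on the stoichiometric melt [4,5], Kulkarni and Stroud [6] simulated five concentrations between $x=0.2$ and $0.8$ with 64 atoms. They found metallic behavior throughout, and a weak resistivity maximum which they interpreted by Faber–Ziman theory. They also found remnants of covalent bond angles, which that theory ignores. The size of the cell is a further concern. For sodium, Pozzo *et al.* [7] needed at least 1024 atoms, and found $\Gamma$-point sampling inadequate even with 2000.

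Rigorous results exist for simpler disorder of small strength $\lambda$, for which $\ell\sim\lambda^{-2}$. Spohn [8] and Erdős and Yau [9] derived the Boltzmann equation for Gaussian potentials. Erdős, Salmhofer and Yau [10] went beyond the collision time, as did Hernández [11] for potentials with a finite range of dependence. Black, Drogin and Hernández [12] gave a resolvent method for independent Gaussian site energies on a lattice. Recent preprints on lattices with independent site energies reach much finer energy resolution [13–15]. These works concern infinite systems or cells longer than $\ell$. The finite-volume theorem of Yang and Yin [15], for example, requires a volume $\Omega\gg\lambda^{-6}$.

Here we prove the Faber–Ziman law for a correlated, non-Gaussian liquid, with no assumption of independence or finite range. We lower the required volume to $\Omega\ge\lambda^{-2-\epsilon}$ and show that the exponent 2 cannot be improved. To our knowledge neither result has been proved before. The threshold is where the scattering rate equals the level spacing, a crossover familiar from mesoscopic physics [16].

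Section II defines the model and gives three preliminary estimates. Section III contains the results and their proofs. Section IV discusses their application and limits.

## II. Method and Calculational Details

We set $\hbar=m=e=1$ and use a cubic cell of side $L\ge1$ and volume $\Omega$. The basis consists of the plane waves $\mathbf p\in\mathbf k+(2\pi/L)\mathbb Z^3$ with $e_p=p^2/2\le E_c$, for a fixed cutoff $E_c$. In this basis

$$H=H_0+\lambda V,\qquad H_0=p^2/2 .$$

"Diagonal" always refers to this basis. The potential $V(\mathbf r)$ is a real periodic random field. It has mean zero, finite moments and a translation-invariant distribution. We write $\mathbb E$ for the average over $V$ at fixed $\mathbf k$. Brackets $\langle\cdot\rangle$ include a uniform average of $\mathbf k$ over the Brillouin zone.

Let $h_n$ be the connected $n$-point function (cumulant) of $V$. We make two assumptions, with a constant $K\ge1$ independent of $L$.

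**(A) Clustering.** For all $n\ge2$, $\ \int|h_n|\,d\mathbf r_1\cdots d\mathbf r_n\le\Omega K^n n!$.

**(B) Isotropy.** Let $W_L(\mathbf q)=\int h_2(0,\mathbf r)e^{-i\mathbf q\cdot\mathbf r}d\mathbf r$. There is a $K$-Lipschitz function $W$ with $0\le W\le K$ such that $|W_L(\mathbf q)-W(q)|\le K/L$ at all reciprocal vectors $\mathbf q\ne0$.

Note that $0\le W_L\le2K^2$. The main example is a sum of bounded, rapidly decaying, spherical ionic potentials $v_a$, with the mean subtracted. Then

$$W(q)=n_i\sum_{a,b}\sqrt{x_ax_b}\,v_a(q)v_b(q)S_{ab}(q),\tag{1}$$

where $n_i=N_a/\Omega$, the $x_a$ are the concentrations, and the $S_{ab}$ are the Ashcroft–Langreth partial structure factors.

In this example (A) follows from a bound of the same form on the ionic Ursell functions. Indeed, $h_n$ is a sum over partitions $\pi$ of its $n$ points, with one ion per block, and $\sum_\pi|\pi|!\le2^nn!$. The Ursell bound holds for a fixed number of independent ions, and for fluids with stable short-range interactions at small activity [17]. For a dense melt it is an assumption, expressing the absence of long-range order. We do not require $K$ to be small, or $V$ to be a sum over ions.

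Put $\mathrm{tr}=\Omega^{-1}\mathrm{Tr}$ and $\delta_\eta(u)=\eta/\pi(u^2+\eta^2)$. The density of states per spin and the Kubo–Greenwood function are

$$N(E)=\mathrm{tr}\,\delta_\eta(H-E),\qquad
\sigma(E,\omega)=\frac{2\pi}{3}\sum_{\alpha=1}^3\mathrm{tr}\big[p_\alpha\delta_\eta(H-E-\omega)\,p_\alpha\delta_\eta(H-E)\big].\tag{2}$$

The conductivity is the integral of $\sigma(E,\omega)$ against $[f(E)-f(E+\omega)]/\omega$, where $f$ is the Fermi function. For degenerate electrons the d.c. value is $\sigma(E_F,0)$.

The energy $E$ lies in a fixed closed interval $J\subset(0,E_c)$. Let $p_E=\sqrt{2E}$, $N_0=p_E/2\pi^2$ and $n_E=p_E^3/3\pi^2$. Define

$$\gamma_j=\pi\lambda^2N_0\int_0^\pi W\!\left(2p_E\sin\tfrac\theta2\right)\cos^j\theta\,\sin\theta\,d\theta,\qquad
\gamma=\gamma_0-\gamma_1=\frac{\lambda^2}{4\pi p_E^3}\int_0^{2p_E}q^3W(q)\,dq .\tag{3}$$

The mean free path is $\ell=p_E/\gamma$.

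**Conventions.** Fix $0<\epsilon\le1$, and put $\kappa=c_0\epsilon$ and $\Lambda=\lambda^{-\kappa}$. The absolute constant $c_0>0$ is chosen last, and $\lambda$ is taken sufficiently small. Except in Lemma 2 and Theorem 2, we assume

$$\Omega\ge\lambda^{-2-\epsilon},\qquad\lambda^{2+\kappa}\le\eta\le\lambda^{2-\kappa},\qquad|\omega|\le\lambda^{2-\kappa}.\tag{4}$$

Constants $C$ depend only on $K,J,E_c,\epsilon$. An exponent $c$ is a positive absolute multiple of $\epsilon$, independent of $c_0$, and may decrease from line to line. For numbers, $A\prec B$ or $A=O_\prec(B)$ means $|A|\le C\Lambda^jB$ for some absolute $j$. In particular $\log(1/\lambda)\prec1$.

For random matrices, let $\|X\|$ be the operator norm and $\|X\|_m=(\mathbb E\,\mathrm{tr}|X|^m)^{1/m}$. Call $X$ *negligible* if $\|X\|_m=O(\lambda^D)$ for all $m$ and $D$. We write $X\prec B$ if $\|X\|\prec B$ holds surely after a negligible matrix is removed. Bounds $\|X\|_m\le C_m\Lambda^jB$ for all $m$ imply $X\prec B$: remove the singular values above $\Lambda^{j+1}B$ and use Markov's inequality.

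All matrices below have $m$-norms bounded by powers of $1/\lambda$. By Hölder's inequality, products with a negligible factor are therefore negligible, and so are their traces. The splittings respect translations, so the same holds for their action on the vectors $|\mathbf r\rangle$ defined below. We omit such terms.

**Sampling of the Brillouin zone.** Write $\int_p=\int_{e_p\le E_c}d^3p/(2\pi)^3$, and set

$$d(e)=(|e-E|+\lambda^2)^{-1},\qquad s=\mathrm{tr}\,d(H_0).$$

For a Lipschitz function $F(e,\mathbf p)$ define

$$\|F\|_*=\sup\,\big(|F|+|\nabla_pF|+\lambda^2|\partial_eF|\big)/d(e).$$

In traces and integrals, $F$ is evaluated at $e=e_p$.

**Lemma 1.** *Outside a set of $\mathbf k$ of probability $O_\prec(\lambda^{\epsilon/18})$, all $F$ simultaneously satisfy*

$$\Big|\mathrm{tr}F-\int_pF\Big|\le\lambda^{\epsilon/18}\|F\|_* .\tag{5}$$

*Moreover, $\langle s\rangle\prec1$ and $\mathrm{Var}\,s\le C\lambda^\epsilon$.*

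*Proof.* We use Kendall's method for a randomly shifted lattice [18]. Let $I\subset[0,E_c]$ be an interval of length $\delta$, and let $|\mathbf y|\le L/2$. As a function of $\mathbf k$, the sum $\mathrm{tr}[1_I(e_p)e^{i\mathbf p\cdot\mathbf y}]$ has mean $\int_p1_Ie^{i\mathbf p\cdot\mathbf y}$. Its other Fourier coefficients, indexed by $\mathbf n\in\mathbb Z^3\setminus\{0\}$, are

$$\frac1{2\pi^2R}\int_{e_p\in I}p\sin(pR)\,dp,\qquad R=|L\mathbf n+\mathbf y|\ge L|\mathbf n|/2 .$$

They are bounded by $C\min(\delta,1/R)/R$. By Parseval's identity, the variance of the sum is at most $C\delta/\Omega$.

Take $\mathbf y=0$ and write $d(e)=\int_{|e-E|}^\infty(t+\lambda^2)^{-2}dt$. The standard deviation of $s$ is then at most

$$C\int_0^\infty\frac{(t/\Omega)^{1/2}}{(t+\lambda^2)^2}\,dt\le C(\lambda^2\Omega)^{-1/2}.$$

Its mean is $\int_pd\prec1$.

Now divide $[0,E_c]$ into intervals of length $\delta\simeq\lambda^{2+\epsilon/9}$, and put $Y=\lambda^{-\epsilon/9}\le L/2$. A function with $|\phi|+|\nabla\phi|\le1$ on the cutoff ball extends to a periodic Lipschitz function on a fixed cube. By Jackson's theorem it is within $C/Y$ of a trigonometric polynomial with bounded coefficients and $O(Y^3)$ fixed frequencies $|\mathbf y|\le Y$. Hence

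$$\Big\langle\sup_\phi\Big|\mathrm{tr}(1_I\phi)-\int_p1_I\phi\Big|\Big\rangle\le C\delta/Y+CY^3(\delta/\Omega)^{1/2}\le C\delta\lambda^{\epsilon/9}.$$

If $\|F\|_*\le1$, replacing $e$ by the midpoint $e_I$ of its interval costs at most $C\delta\lambda^{-2}(s+\langle s\rangle)$. Sum the displayed bound with weights $d(e_I)$. The supremum over such $F$ of the left side of (5) then has mean $O_\prec(\lambda^{\epsilon/9})$. Markov's inequality completes the proof. ∎

We call $\mathbf k$ *good* if (5) holds. For good $\mathbf k$ we have $s\prec1$.

**Size of the potential.** Let $|\mathbf r\rangle$ have components $\Omega^{-1/2}e^{-i\mathbf p\cdot\mathbf r}$, so that $V=\int V(\mathbf r)|\mathbf r\rangle\langle\mathbf r|\,d\mathbf r$. Write $X(\mathbf r,\mathbf r')=\langle\mathbf r|X|\mathbf r'\rangle$ and $\partial_{\mathbf r}=\delta/\delta V(\mathbf r)$. For a polynomial $F$ in the entries of $V$, the relation between moments and cumulants reads

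$$\mathbb E[V(\mathbf r_0)F]=\sum_{n\ge1}\frac1{n!}\int h_{n+1}(\mathbf r_0,\dots,\mathbf r_n)\,\mathbb E[\partial_{\mathbf r_1}\cdots\partial_{\mathbf r_n}F]\,d\mathbf r_1\cdots d\mathbf r_n .\tag{6}$$

The next lemma is a noncommutative Khintchine inequality for the liquid.

**Lemma 2.** *Assume (A). For every $L\ge1$, every $\mathbf k$, every nonrandom diagonal $b\ge0$ and every even $m$,*

$$\|bVb\|_m\le C_m\|b\|\,(\mathrm{tr}\,b^2)^{1/2}.$$

*Proof.* Put $X=bVb$ and $u_{\mathbf r}=b|\mathbf r\rangle$, and let $\beta=\|u_{\mathbf r}\|^2=\mathrm{tr}\,b^2$. Apply (6) to $\mathrm{tr}X^m=\Omega^{-1}\int V(\mathbf r)\,(u_{\mathbf r},X^{m-1}u_{\mathbf r})\,d\mathbf r$. A term with $n$ derivatives is a product of $n+1$ factors $(u,X^iu')$, whose exponents sum to $j=m-n-1$.

For $j>0$, the Cauchy–Schwarz and Jensen inequalities bound each factor by

$$\beta^{1-i/j}\,(u,|X|^ju)^{i/2j}\,(u',|X|^ju')^{i/2j}.$$

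By Hölder's inequality and translation invariance, the mean of the product is at most $\beta^n\,\mathbb E\,\mathrm{tr}(b^2|X|^j)$. This also holds for $j=0$. Since $\mathrm{tr}\,1\le C$, we have $\beta\le C\|b\|^2$, and (A) gives

$$\|X\|_m^m\le C_m\sum_{n=1}^{m-1}\big(\|b\|\beta^{1/2}\big)^{n+1}\|X\|_m^{m-n-1}.$$

This implies the claim. ∎

**The resolvent.** Below, $z$ is one of $E\pm i\eta$ and $E+\omega\pm i\eta$. Define

$$\eta_0=\Lambda\lambda^2(1+s),\qquad w=|H_0-E-i\eta_0|^{-1/2},\qquad T=\lambda wVw,\qquad G=(H-z)^{-1}=w\tilde Gw .$$

**Lemma 3.** *For every $\mathbf k$, $\ T\prec1$, $\ \tilde G\prec1+s$, and $\mathrm{tr}\,G^*G\prec\lambda^{-2}(1+s)^2$.*

*Proof.* We have $\mathrm{tr}\,w^2\le2s$ and $\|w\|^2\le1/\eta_0$, so Lemma 2 gives $\|T\|_m\le C_m\Lambda^{-1/2}$. Removing the eigenvalues of $T$ of modulus above $1/4$ therefore changes $H$ negligibly. By the resolvent identity it also changes $G$ negligibly.

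After this removal, put $z_0=E+i\eta_0$. The matrix $w(H-z_0)w$ is within $1/4$ of a unitary, so its inverse has norm at most 2. Since $|z-z_0|\le3\eta_0$, the identity

$$G(z)=G(z_0)+(z-z_0)G(z_0)^2+(z-z_0)^2G(z_0)G(z)G(z_0)$$

gives $\|\tilde G\|\le C\eta_0/\eta$. The last claim follows from $\mathrm{tr}\,G^*G=|\mathrm{Im\,tr}\,G|/\eta$. ∎

## III. Results

We begin with the density of states and the conductivity.

**Theorem 1.** *There is an absolute constant $c_0>0$ such that, under (A), (B) and (4), for all $E\in J$ and all sufficiently small $\lambda$,*

$$\big\langle|N(E)-N_0|\big\rangle\le C\lambda^\kappa,\qquad
\left\langle\left|\sigma(E,\omega)-\frac{n_E(\gamma+2\eta)}{(\gamma+2\eta)^2+\omega^2}\right|\right\rangle\le C\lambda^{-2+\kappa}.\tag{7}$$

The absolute values are inside the averages, so (7) controls a single configuration at a single $\mathbf k$ point. There is no upper limit on $\Omega$.

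*Proof.* Put $G_j=G(z_j)$ and $\Phi=\mathrm{tr}(aG_1aG_2)$. Define $\Phi_0$ in the cases needed for (2) as follows.

| $a$ | $z_1$ | $z_2$ | $\Phi_0$ |
|---|---|---|---|
| $1$ | $E+i\eta$ | $E-i\eta$ | $\pi N_0/\eta$ |
| $p_\alpha$ | $E+\omega+i\eta$ | $E-i\eta$ | $\pi n_E/(\gamma+2\eta-i\omega)$ |
| $p_\alpha$ | $E+\omega+i\eta$ | $E+i\eta$ | $0$ |

We shall show that, for good $\mathbf k$,

$$\mathbb E|\Phi-\Phi_0|^2\prec\lambda^{-4+c}.\tag{8}$$

For such $\mathbf k$ we have $\tilde G\prec1$, $\mathrm{tr}\,w^2\prec1$ and $w^2\prec d\le\lambda^{-2}$.

Steps 1–3 treat a Gaussian $V$. They follow the strategy of Ref. [12], in which a fourth-power bound on the resolvent controls the errors in self-consistent equations. Here that bound comes from Lemma 1, which is what permits $L\ll\ell$. Steps 4 and 5 pass to the liquid.

**Step 1: Fluctuations of the resolvent.** We claim that every unit vector $\psi$ satisfies

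$$\int|\langle\mathbf r|w\psi\rangle|^4\,d\mathbf r\prec\lambda^{-2+c}.\tag{9}$$

Write $w_i=w(\mathbf p_i)$ and $\psi_i=\psi(\mathbf p_i)$. The integral is at most $\Omega^{-1}\sum\prod_{i=1}^4w_i|\psi_i|$, summed over $\mathbf p_1-\mathbf p_2=\mathbf p_4-\mathbf p_3=:\mathbf q$. By the symmetry $2\leftrightarrow4$ we may impose $|\mathbf p_1-\mathbf p_4|\le q$, at the cost of a factor 2. Each product is at most $\frac12(|\psi_1\psi_2|^2w_3^2w_4^2+|\psi_3\psi_4|^2w_1^2w_2^2)$. The integral is thus at most

$$2\sup_{\mathbf q,\mathbf p_1}\ \Omega^{-1}\sum_{|\mathbf p-\mathbf p_1|\le q}w^2(\mathbf p)\,w^2(\mathbf p-\mathbf q).$$

Put $\theta=\lambda^{\epsilon/36}$. A slab of width $2\theta$ in momentum space meets a sphere of radius $p$ in an area of at most $4\pi p\theta$. Majorize its indicator by a $1/\theta$-Lipschitz function supported in the doubled slab. Then (5) gives $\mathrm{tr}(w^21_{\rm slab})\prec\theta$. Any such slab therefore contributes $O_\prec(\theta\lambda^{-2})$ to the sum.

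If $q\le\theta$, the whole sum lies in one slab. If $q>\theta$, remove the slab $|\mathbf p\cdot\mathbf q-q^2/2|\le\theta q$. Outside it $|e_p-e_{p-q}|\ge\theta^2$, so one factor $w^2$ is at most $2\theta^{-2}$. The remainder is $O_\prec(\theta^{-2})$, and (9) follows.

The Gaussian Poincaré inequality gives

$$\mathrm{Var}\,F\le2K^2\,\mathbb E\int|\partial_{\mathbf y}F|^2d\mathbf y.\tag{10}$$

Let $\phi\prec1$ be diagonal and nonrandom. Then $\partial_{\mathbf y}(G\phi)(\mathbf r,\mathbf r')=-\lambda G(\mathbf r,\mathbf y)(G\phi)(\mathbf y,\mathbf r')$. Up to conjugation, each factor has the form $\langle\mathbf y|w\psi\rangle$ with $\|\psi\|\prec1$. By (9) and (10), $\mathrm{Var}\,(G\phi)(\mathbf r,\mathbf r')\prec\lambda^c$.

Define

$$\mathcal S[X]=\lambda^2\iint h_2(\mathbf r,\mathbf r')X(\mathbf r,\mathbf r')\,|\mathbf r\rangle\langle\mathbf r'|\,d\mathbf r\,d\mathbf r' .$$

It satisfies $\mathrm{tr}(\mathcal S[X]Y)=\mathrm{tr}(X\mathcal S[Y])$. If $Y\prec1$ is any random matrix, then $(wYw)(\mathbf r',\mathbf r)\prec1$. The variance bound and (A) therefore give

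$$\mathbb E\big|\mathrm{tr}\big(\mathcal S[G\phi-\mathbb EG\phi]\,wYw\big)\big|\prec\lambda^{2+c}.\tag{11}$$

For diagonal $f$, the matrix $\mathcal S[f]$ is diagonal with entries $\lambda^2\Omega^{-1}\sum_{\mathbf p'}W_L(\mathbf p-\mathbf p')f(\mathbf p')$. Suppose $\|f\|\prec\lambda^{-2}$ and $\mathrm{tr}|f|\prec1$. By (B), replacing $W_L$ with $W$ then costs

$$O_\prec(\lambda^2/L+1/\Omega)=O_\prec(\lambda^{2+c}).\tag{12}$$

**Step 2: The density of states.** Take $\mathrm{Im}\,z>0$. The matrix $g=\mathbb EG$ is diagonal, with $\mathrm{Im}\,g\ge0$, $\|g\|\le1/\eta$ and $\mathrm{tr}|g|\prec1$. Gaussian integration by parts gives

$$(H_0-z-\mathcal S[g])\,g=1+\mathbb E\big(\mathcal S[G-g]\,G\big).$$

Since $\mathcal S[g]\prec\lambda^2$ and $\mathrm{Im}\,\mathcal S[g]\ge0$, the diagonal matrix $M'=(H_0-z-\mathcal S[g])^{-1}$ obeys $|M'|\prec d$. Let $\phi$ be the conjugate phase of $g-M'$. Applying (11) with $Y=\lambda^2\tilde G\phi M'$ gives $\mathrm{tr}|g-M'|\prec\lambda^c$.

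For all $\mathbf p$ in the cutoff ball, put

$$\Sigma(\mathbf p)=\lambda^2\Omega^{-1}\sum_{\mathbf p'}W(|\mathbf p-\mathbf p'|)\,g(\mathbf p').$$

Then $\mathrm{Im}\,\Sigma\ge0$ and $|\Sigma|+|\nabla\Sigma|\prec\lambda^2$, so $\|(e-z-\Sigma)^{-1}\|_*\prec1$. By (12), this inverse differs from $M'$ by $O_\prec(\lambda^cd)$. Although $\Sigma$ depends on $\mathbf k$, the bound (5) holds for all $F$ at once. Hence

$$\Sigma(\mathbf p)=\lambda^2\int_{p'}\frac{W(|\mathbf p-\mathbf p'|)}{e_{p'}-z-\Sigma(\mathbf p')}+O_\prec(\lambda^{2+c}).$$

On each ray, freeze $\Sigma(\mathbf p')$ at its value for $p'=p_E$. This changes the integral by $O_\prec(\int\lambda^2|e-E|\,d^2\,de)=O_\prec(\lambda^2)$. The radial integral is now the Cauchy transform of a bounded function that is Lipschitz near $E$. It is evaluated in the upper half plane within $O_\prec(\lambda^2)$ of $E$, so it differs from its boundary value by $O_\prec(\lambda^2)$. Thus

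$$\Sigma(\mathbf p)=\lambda^2\big[\xi+O_\prec(\lambda^c+|e_p-E|)\big],\qquad
\xi=\int_{p'}\frac{W(|\mathbf p_0-\mathbf p'|)}{e_{p'}-E-i0},\tag{13}$$

where $\mathbf p_0$ is any vector of length $p_E$. Note that $2\lambda^2\,\mathrm{Im}\,\xi=\gamma_0$.

Put $\zeta=z+\lambda^2\xi$, using $\bar\xi$ if $\mathrm{Im}\,z<0$, and let $M=(H_0-\zeta)^{-1}$. We have shown that

$$\mathrm{tr}|g-M|\prec\lambda^c.\tag{14}$$

By (5), $\mathrm{Im\,tr}\,g=\pi N_0+O_\prec(\lambda^c)$ for $\mathrm{Im}\,z>0$. So $\mathbb E\Phi-\Phi_0\prec\lambda^{-2+c}$ when $a=1$.

**Step 3: The conductivity.** Let $a=p_\alpha$. Insert $G_1=M_1-M_1(\lambda V+\zeta_1-z_1)G_1$ in $\Phi$ and integrate by parts:

$$\begin{aligned}\mathbb E\Phi={}&\mathrm{tr}(a^2M_1g_2)+\mathbb E\,\mathrm{tr}\big\{(\mathcal S[G_1]-\zeta_1+z_1)\,G_1aG_2aM_1\big\}\\&+\mathbb E\,\mathrm{tr}\big\{\mathcal S[G_2aM_1]\,G_1aG_2\big\}.\end{aligned}\tag{15}$$

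Here $M_1\prec\lambda^{-2}$, and $G_1aG_2=wYw$ with $Y\prec\lambda^{-2}$. By (11), we may replace $G_j$ with $g_j$ inside $\mathcal S$ at a cost $O_\prec(\lambda^{-2+c})$. Also, for diagonal $\phi$ with $|\phi|\prec\lambda^c+|e_p-E|$,

$$\mathrm{tr}(\phi G_1aG_2)\prec\|\phi w^2\|\,\mathrm{tr}\,w^2\prec\lambda^{-2+c}.\tag{16}$$

By (12), (13) and (16), the second term of (15) is $O_\prec(\lambda^{-2+c})$.

For the other two terms, let $\chi$ be a bounded Lipschitz function with average $\bar\chi$ on the sphere $p=p_E$. Since $\|\lambda^2\chi M_1M_2\|_*\prec1$ and $\int|e-E|\,d^2\,de\prec1$, Eq. (5) gives

$$\mathrm{tr}(\chi M_1M_2)=N_0\bar\chi\,\mathcal I+O_\prec(\lambda^{-2+c}),\qquad\mathcal I=\int_{-\infty}^\infty\frac{de}{(e-\zeta_1)(e-\zeta_2)} .$$

Use this with $\chi=a^2$ and with $\chi(\mathbf p')=W(|\mathbf p-\mathbf p'|)p'_\alpha$, together with (12) and (14). The first term of (15) becomes $n_E\mathcal I/2+O_\prec(\lambda^{-2+c})$. Rotational symmetry gives

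$$\mathcal S[g_2aM_1]=\frac{\gamma_1\mathcal I}{2\pi}\,a+O_\prec(\lambda^c+|e_p-E|).$$

Applying (16) again, we obtain

$$\Big(1-\frac{\gamma_1\mathcal I}{2\pi}\Big)\mathbb E\Phi=\frac{n_E\mathcal I}2+O_\prec(\lambda^{-2+c}).$$

In the third row of the table, $\mathcal I=0$. In the second, $\mathcal I=2\pi/(\gamma_0+2\eta-i\omega)$, and the prefactor equals $(\gamma+2\eta-i\omega)/(\gamma_0+2\eta-i\omega)$. Its inverse is $O_\prec(1)$. Thus $\mathbb E\Phi-\Phi_0\prec\lambda^{-2+c}$ in every case.

Finally, for either choice of $a$,

$$\partial_{\mathbf y}\Phi=-\frac\lambda\Omega\big(G_1aG_2aG_1+G_2aG_1aG_2\big)(\mathbf y,\mathbf y)\prec\frac{\lambda^{-3}}\Omega .$$

By (10), $\mathrm{Var}\,\Phi\prec\lambda^{-6}/\Omega\le\lambda^{-4+\epsilon}$. This proves (8) for Gaussian $V$.

**Step 4: Reduction to an energy shell.** Now let $V$ be any field obeying (A) and (B). We eliminate the states far from $E$, so that a cumulant expansion will converge. Set

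$$\Delta=\lambda^{15/8},\qquad\mu=\lambda\Delta^{-1/2}=\lambda^{1/16}.$$

Let $P$ project on $|e_p-E|\le\Delta$. Put $Q=1-P$, $U=Q\,\mathrm{sgn}(H_0-E)$ and $B=PTUTP$.

The mean $\mathbb EB=w^2\Theta$ is real and diagonal, and $\|\Theta\|\le C\lambda^2s$. The matrix $\Theta$ depends only on the covariance of $V$. Define

$$H'=P(H-\Theta)P .$$

Let $G'=w\tilde G'w$ be its resolvent on the range of $P$, extended by zero. Since $\|w^2\Theta\|\le C/\Lambda$, the proof of Lemma 3 gives $\tilde G'\prec1$.

Put $A=w(H-z)w$. Lemma 2 with $b=wQ$ gives $QAQ=U+O_\prec(\mu)$. The block equation $QA\tilde GP=0$ then yields

$$Q\tilde GP=-UTP\tilde GP+O_\prec(\mu).$$

Substitute this in $PA\tilde GP=P$ and multiply by $\tilde G'$. Because $PAP-\mathbb EB=Pw(H'-z)wP$, the result is

$$P\tilde GP-\tilde G'=\tilde G'(B-\mathbb EB)\tilde GP+O_\prec(\mu).\tag{17}$$

With $R=w^2U$, the entries of $B$ are $\lambda^2w(\mathbf p)w(\mathbf p')\sum_{\mathbf t}R(\mathbf t)V_{\mathbf{pt}}V_{\mathbf{tp}'}$. The variance of this sum is a double sum over $\mathbf t,\mathbf t'$, containing two pairings and a fourth cumulant. The pairings force $\mathbf t'=\mathbf t$ and $\mathbf t'=\mathbf p+\mathbf p'-\mathbf t$, respectively. Each is at most $C\Omega^{-1}\mathrm{tr}R^2$, by Cauchy–Schwarz. By (A), the fourth cumulant contributes at most $C\Omega^{-1}(\mathrm{tr}|R|)^2$. Hence

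$$\|B-\mathbb EB\|_2^2\le C\lambda^4(\mathrm{tr}\,w^2)^2\big[\mathrm{tr}R^2+(\mathrm{tr}|R|)^2\big]\prec\lambda^4/\Delta=\lambda^2\mu^2 .$$

Multiply (17) by $w$ on both sides. Since $\|w\|^2\le\lambda^{-2}$ and $\mathrm{tr}\,w^4\prec\lambda^{-2}$, we get $\|PGP-G'\|_2\prec\mu/\lambda$. The blocks of $G$ containing a $Q$ have 2-norm $\prec(\mathrm{tr}\,w^4Q)^{1/4}(\mathrm{tr}\,w^4)^{1/4}\prec\mu^{1/2}/\lambda$.

Let $\Phi'$ be $\Phi$ with $G'$ in place of $G$. Cauchy–Schwarz now gives

$$\mathbb E|\Phi-\Phi'|^2\prec\mu\lambda^{-4}.\tag{18}$$

**Step 5: Removal of the higher correlations.** Let $V^g$ be an independent Gaussian field with the covariance of $V$. It satisfies (A) and (B) and has the same $\Theta$. Put $V_u=\sqrt u\,V+\sqrt{1-u}\,V^g$. For polynomial $F$, Eq. (6) gives the interpolation formula used by Brailovskaya and van Handel for independent summands [19]:

$$\mathbb EF(V)-\mathbb EF(V^g)=\frac12\int_0^1du\sum_{n\ge3}\frac{u^{n/2-1}}{(n-1)!}\int h_n\,\mathbb E\,\partial^nF(V_u).\tag{19}$$

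For $\mathrm{Im}\,z>0$ write $G'=i\int_0^\infty e^{-it(H'-z)}P\,dt$, and use the adjoint for $\mathrm{Im}\,z<0$. Truncate at $t_*=\Lambda/\eta$. The error $e^{-\Lambda}/\eta$ is negligible. Take $F=|\Phi'-\Phi_0|^2$ with these truncated resolvents.

The derivative $\partial_{\mathbf r}H'$ has rank one and norm $\lambda\beta$, where $\beta=\mathrm{tr}P\le C\Delta s\prec\Delta$. For $n\ge1$, Duhamel's formula bounds the unnormalized trace norm of $\partial^ne^{-itH'}$ by $(\lambda\beta t)^n$. Therefore

$$|\Phi'|\le C\eta^{-2}\beta,\qquad|\partial^n\Phi'|\le C\eta^{-2}\Omega^{-1}(2\lambda\beta t_*)^n .$$

By Leibniz's rule, uniformly in $n\ge1$ and in the potential,

$$\partial^nF\prec\lambda^{-8}\Delta\,\Omega^{-1}(4\lambda\beta t_*)^n .$$

Note that $\lambda\beta t_*\prec\Delta/\lambda=\lambda^{7/8}$ is small.

To justify (19) for this $F$, expand the propagators in Dyson series. The absolute series for $\partial^nF$ is bounded by an $n$-independent multiple of $(4\lambda\beta t_*)^n\exp(4\lambda t_*\|PV_uP\|)$. This exponential is integrable, for the following reason. A unit vector $\psi$ in the shell has $|\psi(\mathbf r)|^2\le\beta$. By (A), $(\psi,V\psi)$ then has exponential moments for parameters below $1/K\beta$. Also, $\|PVP\|$ is at most twice the maximum of $|(\psi,V\psi)|$ over a finite net. The Gaussian part has all exponential moments. Dominated convergence therefore extends (19) to $F$.

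Inserting (A) in (19) gives

$$\mathbb EF(V)-\mathbb EF(V^g)\prec\lambda^{-8}\Delta\sum_{n\ge3}n(4K\lambda\beta t_*)^n\prec\lambda^{-11}\Delta^4=\lambda^{-4+1/2}.$$

Combine this with the Gaussian case and with (18) for both fields. This proves (8) for $V$.

**Step 6: Averaging over k.** For every $\mathbf k$, Lemma 3 gives $|\Phi-\Phi_0|\prec\lambda^{-2}(1+s)^2$. By Lemma 1, the $\mathbf k$ that are not good satisfy

$$\big\langle(1+s)^21_{\rm bad}\big\rangle\le2(1+\langle s\rangle)^2\,\mathrm{Prob}({\rm bad})+2\,\mathrm{Var}\,s\prec\lambda^c .$$

Hence $\langle|\Phi-\Phi_0|\rangle\prec\lambda^{-2+c}$. Insert $\delta_\eta=(G-G^*)/2\pi i=\eta GG^*/\pi$ in (2). This gives (7) with $\Lambda^j\lambda^c$ in place of $\lambda^\kappa$. The numbers $j$ and $c/\epsilon$ are absolute, so we may choose $c_0$ small enough that $(j+1)\kappa\le c$. ∎

We next consider the dependence on concentration. Take a family of alloys, $0\le x\le1$, obeying (A) and (B) with a common $K$. Let $k_F(x)$ be the free-electron Fermi wave number. Suppose that $k_F^2/2$ stays in a closed interval interior to $J$, and that $\int_0^{2k_F}q^3W\,dq\ge1/K$. Fix $E_F$ by the mean electron number, and take $\eta=\lambda^{2+\kappa}$ and $\Omega\ge\lambda^{-2-\epsilon}$.

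**Corollary.** *Uniformly in $x$,*

$$\frac1{\langle\sigma(E_F,0)\rangle}=\rho_{FZ}(x)\,[1+O(\lambda^\kappa)],\qquad
\rho_{FZ}(x)=\frac{3\pi\lambda^2}{4k_F^6}\int_0^{2k_F}q^3W(q)\,dq .\tag{20}$$

*At each $x$, one configuration and one random $\mathbf k$ give $\rho_{FZ}$ with relative error $O(\lambda^{\kappa/2})$, with probability $1-O(\lambda^{\kappa/2})$.*

*Proof.* By the Hoffman–Wielandt inequality, the ordered eigenvalues of $H$ and $H_0$ satisfy

$$\Omega^{-1}\,\mathbb E\sum_i(E_i-e_i)^2\le\lambda^2\|V\|_2^2\le C\lambda^2 .$$

So the mean number of levels per unit volume that move by more than $\lambda^{2/3}$ is $O(\lambda^{2/3})$. It follows that $E_F=k_F^2/2+O(\lambda^{2/3})$. Now use (3), (7), the bound $\eta/\gamma=O(\lambda^\kappa)$, and Markov's inequality. ∎

With (1), Eq. (20) is the Faber–Ziman formula. Suppose $\rho_{FZ}$ has a nondegenerate maximum at $x_0$, in the sense that $\rho_{FZ}(x_0)-\rho_{FZ}(x)\ge\lambda^2(x-x_0)^2/C$ for all $x$. Then (20) places every global maximum of $1/\langle\sigma\rangle$ within $O(\lambda^{\kappa/2})$ of $x_0$.

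Finally, we show that neither the size condition nor the choice of $\mathbf k$ can be dropped.

**Theorem 2.** *Assume (A). Let $0<\eta\le\lambda^2$ and $\lambda\to0$.*

*(a) If $\Omega\le\lambda^{-2+\epsilon}$, then*

$$\int_J\langle\sigma(E,0)\rangle\,dE\ge\frac{1-o(1)}{2\eta}\int_Jn_E\,dE .$$

*(b) Let $\mathbf k=0$ and $\Omega\le\lambda^{-3+\epsilon}$. If $E\in J$ is at least $\pi^2/2L^2$ from every multiple of $2\pi^2/L^2$, then $N(E)\to0$ in probability.*

The bound in (a) is the value for electrons that are not scattered at all. When $\eta\ll\gamma$ on $J$, it exceeds the Faber–Ziman value by a diverging factor. The condition in (b) covers half of each period in energy.

*Proof.* (a) Averaging $\Omega^{-1}\sum_{\mathbf p}$ over $\mathbf k$ gives $\int_p$. Fix $\mathbf p$, and put $\delta=\lambda^{\epsilon/4}/\Omega$ and $b^2=(|H_0-e_p|+\delta)^{-1}$.

We have $e_{p+q}-e_p=\mathbf p\cdot\mathbf q+q^2/2$, and $\sum1/q\le C\Omega$ over the nonzero reciprocal vectors with $q\le2\sqrt{2E_c}$. Two bounds follow. The momenta having another level within $2\delta$ of $e_p$ have measure at most $C\delta\Omega=o(1)$. The other levels contribute at most $C\log(1/\lambda)$ to $\int_p\mathrm{tr}\,b^2$. So, outside a set of measure $o(1)$, the level $e_p$ is isolated and $\mathrm{tr}\,b^2\le2\lambda^{-\epsilon/4}$.

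For these $\mathbf p$, Lemma 2 gives $\|\lambda bVb\|_m\le C_m\lambda^{\epsilon/4}$. Use $\mathbb E\|X\|^m\le\Omega\|X\|_m^m$ with $m>16/\epsilon$. Then $\|\lambda bVb\|\le\lambda^{\epsilon/8}$ with probability $1-o(1)$.

On the circle $|z-e_p|=\delta$ we have $|H_0-z|^{-1}\le3b^2$. The Neumann series shows that the resolvents of $H$ and $H_0$ differ there by $O(\lambda^{\epsilon/8}/\delta)$. Integrating around the circle gives an eigenvector of $H$ within $o(1)$ of the plane wave $\mathbf p$, with eigenvalue within $\delta$ of $e_p$. Different plane waves give different eigenvectors.

In the eigenbasis of $H$, all terms of $\sigma$ are nonnegative. Keep only the diagonal terms of the eigenvectors just found. Since $\int\delta_\eta^2=1/2\pi\eta$, they contribute

$$\frac{1-o(1)}{3\eta}\int_p p^2\,1_J(e_p)=\frac{1-o(1)}{2\eta}\int_Jn_E\,dE .$$

(b) The free levels are multiples of $2\pi^2/L^2$. An integer $n$ has at most $n^{1/2+o(1)}$ representations as a sum of three squares, so each level has multiplicity at most $L\lambda^{-o(1)}$. For $b^2=|H_0-E|^{-1}$ this gives $\|b\|\le CL$ and $\mathrm{tr}\,b^2\le\lambda^{-o(1)}$.

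Since $\lambda L\le\lambda^{\epsilon/3}$, Lemma 2 gives, as in (a), $\|\lambda bVb\|\le1/2$ with probability $1-o(1)$. On this event $(H-E)^{-1}=bXb$ with $\|X\|\le2$. Hence

$$N(E)\le\eta\,\mathrm{tr}(H-E)^{-2}\le4\eta\,\mathrm{tr}\,b^4\le\lambda^{2\epsilon/3-o(1)}.\qquad∎$$

## IV. Discussion and Conclusions

Kulkarni and Stroud observed qualitative consistency with Faber–Ziman theory at five concentrations. For weak scattering, Theorem 1 turns this into a quantitative law at every concentration. The density of states is metallic, the optical conductivity has the Drude form, and the resistivity is (20). Correlations of three or more ions, including bond angles, enter only the error term. Two such liquids with the same density, potentials and partial structure factors therefore have the same leading resistivity.

Theorems 1 and 2 also identify what controls the size of the cell. It is the number of levels within one collision width,

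$$\Omega N_0\gamma=\frac{3ZN_a}{2k_F\ell},$$

where $Z$ is the mean valence. A cell as long as the mean free path would hold of order $(k_F\ell)^3$ atoms, and this is unnecessary.

For liquid GaAs, take $Z=4$, $k_F\approx1.8$ Å$^{-1}$, and the conductivity $0.84\times10^4$ ohm$^{-1}$cm$^{-1}$ of Ref. [6]. Then $k_F\ell\approx6$, and a 64-atom cell has between 60 and 70 levels per width.

For sodium, $k_F\approx0.9$ Å$^{-1}$ and a resistivity near 10 $\mu$ohm cm give $\ell\approx150$ Å. A 1024-atom cell is only about 35 Å long, yet it has roughly ten levels per width. At the $\Gamma$ point, the spacing $2\pi^2/L^2$ falls below $\gamma$ only for several thousand atoms. Both estimates agree with the convergence reported in Ref. [7].

The results have definite limits. We have not evaluated $C$ or $c_0$, so they give no numerical error bar at $k_F\ell\approx6$. They do not place the maximum for Ga$_x$As$_{1-x}$ at $x=0.5$, since that depends on the material inputs in (1). They do not describe semiconducting liquid arsenic, where the scattering is not weak. The potential is local and static, and (A) and (B) remain assumptions for a dense melt. The broadening satisfies $\eta/\gamma\to0$, but we do not take $\eta\to0$ at fixed $\lambda$, a limit addressed for independent lattice disorder in Refs. [13,14].

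In summary, the Faber–Ziman formula is the weak-scattering limit of the supercell Kubo–Greenwood conductivity of a correlated liquid alloy. The convergence is uniform in concentration and holds for single configurations. Up to an arbitrarily small power, $k_F\ell$ atoms are both necessary and sufficient.
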